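# Critical portraits in infinite degree: a classification of all postsingularly finite entire functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An entire function is *postsingularly finite* (psf) if the forward orbits of its critical and finite asymptotic values form a finite set. Extending work of Bielefeld, Fisher and Hubbard [BFH], Poirier [Po, Theorems I.2.4 and I.3.9, Proposition I.3.8] classified psf polynomials. Each is marked by a critical portrait satisfying seven conditions (c.1)–(c.7), and each such portrait marks exactly one monic centered polynomial. We remove the hypothesis that the degree is finite.

**Previous results in infinite degree.**

- Laubner, Schleicher and Vicol [LSV] classified psf exponential maps by external addresses, using [HSS]. Pfrang, Rothgang and Schleicher [PRS] classified the same family by Hubbard trees.
- Building on Benini and Rempe [BR], Pfrang, Petrat, Reinke and Schleicher [PPRS] showed that *some iterate* of each psf entire function has an invariant spider. They also described the landing relation by itineraries. These results start from a given function.
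- After partial results such as [Sh], van Strien [vS] recently proved that a psf topological entire map of parabolic type is realized if and only if it has no Levy cycle. This is the analogue of the criterion from which [BFH] and [Po] start. It takes a topological map as input.

To my knowledge, a combinatorial classification by addresses was known in infinite degree only for the exponential family.

**What is new.** We define critical portraits of infinite degree. A portrait satisfying Poirier's seven conditions is realized if and only if it satisfies two further conditions, which are automatic in finite degree. The realization is unique. Every psf entire function arises in this way, without passing to an iterate. There is no restriction on the order of growth or on the number of tracts or critical points, and periodic critical points are allowed. As in [Po], a function may have several portraits.

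The proof uses neither Thurston's theorem nor [vS]. Realization follows from a direct length–area estimate (§4).

**Borrowed ideas.** Spiders come from [HS], and sectors, itineraries and the counting of crossings from [BFH, Po]. The pullback map is Thurston's; see [HSS, MPR] for entire maps. Extremal length along Teichmüller rays goes back to [Ke] and is also central to [vS]. Lemma 6(b) is a variant of the accessibility arguments of [MB, BR].

**Quoted results.** Besides standard surface topology and Teichmüller's existence and uniqueness theorems, we use the following. Here $K(\tau,\tau')$ is the least dilatation between two marked surfaces, and $\lambda,\mu$ are measured laminations.

- $K(\tau,\tau')=\sup_\lambda \mathrm{Ext}_\tau(\lambda)/\mathrm{Ext}_{\tau'}(\lambda)$ [Ke], and $i(\lambda,\mu)^2\le \mathrm{Ext}_\tau(\lambda)\mathrm{Ext}_\tau(\mu)$ [Mi].
- The extremal length of an essential simple closed curve is attained by the metric of a holomorphic quadratic differential (Jenkins–Strebel).
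- Every cycle of a psf entire function is repelling or superattracting. Every periodic internal ray lands at a repelling periodic point in $\mathbb C$. See [PPRS, §2 and §3.1] and [Re, Appendix B].

## 2. Definitions and main theorem

### Portraits

An *alphabet* $\mathbb A$ is a nonempty countable linearly ordered set in which every element has an immediate predecessor and an immediate successor. An *address* is an element of $\mathbb A^{\mathbb N}$. Addresses are ordered lexicographically, and $\sigma$ is the shift. This is the case of degree $d=\infty$. For $d<\infty$, use instead $\mathbb R/\mathbb Z$ and multiplication by $d$.

Split each address $\theta$ into five *positions*
$$\theta^-<\theta^J<\theta^0<\theta^F<\theta^+,$$
and close the order up to a cyclic order. The positions $\theta^J$ and $\theta^F$ are *J-marks* and *F-marks*, and the others are *sides*. The two neighbours of a mark $x$ are denoted by $x^<$ and $x^>$. The shift preserves superscripts. We write $sx$ for $x$ prefixed by the symbol $s$.

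A *portrait* $\Theta$ is a family of sets of marks, called *critical sets*. Each has at least two elements and is mapped by $\sigma$ to a single eventually periodic mark. The set $V$ of these images must be finite. Put $\Sigma=\bigcup_{n\ge0}\sigma^nV$.

A critical set *separates* two positions outside it if it meets both arcs between them. A *sector* is a maximal set of sides no two of which are separated by a critical set. The *itinerary* of a side $y$ is the sequence of sectors containing $y,\sigma y,\dots$. The itinerary of a J-mark $x$ is that of $x^<$.

A sector is *adjacent* to a critical set $C$ if it contains $x^<$ for some $x\in C$. Let $\mathcal T$ be the resulting bipartite graph of sectors and critical sets. Consider these conditions.

- **(c.1)** Each critical set is finite or has the cyclic order of $\mathbb Z$. The shift maps each sector bijectively onto the set of all sides, preserving cyclic order. The graph $\mathcal T$ is connected.
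- **(c.2)** The critical sets are pairwise disjoint, and none separates two elements of another.
- **(c.3)** Each critical set contains at most one element of $\Sigma$.
- **(c.4)** Every periodic orbit of F-marks in $\Sigma$ meets a critical set.
- **(c.5)** No critical set contains a periodic J-mark.
- **(c.6)** If $\theta^F\in\Sigma$ and the address $t$ are periodic, and $t^+$ has the itinerary of $\theta^+$, then $t=\theta$.
- **(c.7)** Let $x$ be a J-mark in $\Sigma$ or in a critical set. If $x$ has the itinerary of a J-mark in a critical set $C$, then $x\in C$.

For $d<\infty$ these are Poirier's conditions with the same numbers. The order $\theta^J<\theta^F$ encodes his weak unlinking, and the itineraries of $\theta^\pm$ are his $S^\pm(\theta)$. His count (c.1) says that there are $d$ sectors, and it is equivalent to ours by his Lemma II.1.1. His Lemma I.3.10 allows the restriction to periodic $t$ in (c.6).

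### The surface of a portrait

A *leg* is a proper arc in the plane from a finite point, its *foot*, to $\infty$. A *spider* is a finite family of legs that are disjoint except for common feet. Its complementary *faces* are discs, and each face has at most one corner at each foot. When legs $\ell_x$ are labelled by marks, their counterclockwise order at $\infty$ must be the cyclic order of the labels. The two banks of $\ell_x$ then correspond to $x^<$ and $x^>$. We write $a(x)$ for the foot of $\ell_x$.

Assume (c.1) and (c.2), and let $S$ be a spider whose labels include $V$. For each sector $L$, take a copy of $\mathbb C$ slit along the legs $\ell_{\sigma C}$, for all $C$ adjacent to $L$. This is the *sheet* of $L$. Call $S$ *compatible* if no sheet has two slits with a common foot. This holds, for instance, if all feet are distinct.

Let $S$ be compatible. For each $x$ in a critical set, glue the bank $\sigma x^<$ in the sheet of $x^<$ to the bank $\sigma x^>$ in the sheet of $x^>$. Add a branch point for each finite critical set. The result is a Riemann surface $R$ with a holomorphic projection $\pi:R\to\mathbb C$. By Lemma 2 below, $R$ is simply connected and its conformal type does not depend on $S$. The two new conditions are:

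- **(c.8)** No infinite critical set meets $\Sigma$.
- **(c.9)** $R$ is conformally equivalent to $\mathbb C$.

Condition (c.9) is the classical type condition. It is equivalent to recurrence of the random walk on the extended Speiser graph of $R$ [Do, Me], and this graph is determined by $\Theta$.

### Markings

Let $f$ be a transcendental psf function. A *singularity* of $f$ is a critical point or a logarithmic singularity over a finite value.

Let $S$ be a spider whose set of feet $A$ contains the singular values. Each lift of an open leg of $S$ *starts* at a finite point or at a logarithmic singularity. Its other end, the *tail*, tends to $\infty$ in a tract over $\infty$.

We say that $\Theta$ *marks* $f$ if there are such a spider $S=(\ell_x)_{x\in\Sigma}$ and a labelling $\ell'_{sx}$, $s\in\mathbb A$, of the lifts of each $\ell_x$, with these properties.

- **(M1)** The cyclic order of the tails at $\infty$ is that of their labels.
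- **(M2)** $S'=(\ell'_x)_{x\in\Sigma}$ is a spider isotopic to $S$ relative to $A$, leg by leg.
- **(M3)** The feet of J-marks lie in the Julia set. The feet of F-marks are distinct and lie in the Fatou set.
- **(M4)** The critical sets correspond bijectively to the singularities. The set $C$ consists of the labels of all lifts of $\ell_{\sigma C}$ that start at the corresponding singularity.

We use isotopy classes because dynamic rays need not exist. Proposition 9 shows that the J-marks are external addresses in the usual sense. For polynomials, "marks" has Poirier's meaning, applied to a monic centered conjugate.

**Theorem.** *Let $2\le d\le\infty$.*

1. *A portrait of degree $d$ satisfying (c.1)–(c.7) marks a psf entire function if and only if it satisfies (c.8) and (c.9).*
2. *That function is unique up to affine conjugacy.*
3. *Every psf entire function of degree $d$ is marked by a portrait satisfying (c.1)–(c.9).*

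For $d<\infty$, conditions (c.8) and (c.9) are automatic, and this is Poirier's theorem. From now on $d=\infty$.

**Examples.** Take $\mathbb A=\mathbb Z$ and the single critical set $\{sv:s\in\mathbb Z\}$, where $v$ is a strictly preperiodic J-mark. This gives the exponential maps of [LSV].

Next let $\mathbb A$ consist of two copies $(r_n)$ and $(l_n)$ of $\mathbb Z$, and take marks $v<v'$. The critical sets $\{r_nv,l_{-n}v\}$ and $\{r_nv',l_{-n-1}v'\}$, $n\in\mathbb Z$, satisfy (c.1), (c.2), (c.8) and (c.9). Their surface is that of the cosine.

## 3. The topological model

**Lemma 1.** *Assume (c.1) and (c.2).*

*(a) The graph $\mathcal T$ is a tree. If $x_-,x$ are cyclically consecutive in a critical set, then $x_-^>$ and $x^<$ lie in one sector. A sector is adjacent to at most one critical set over each $v\in V$, and its sides have only finitely many first symbols.*

*(b) An eventually periodic side with periodic itinerary is periodic.*

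*(c) Suppose that two pairs of sides are linked and that each pair has a common itinerary. Then all four sides have the same itinerary.*

*(d) Assume also (c.4) and (c.6), and let $\theta^F\in\Sigma$ be periodic. Then no periodic side other than $\theta^+$ has the itinerary of $\theta^+$.*

*Proof.* (a) By (c.2), no critical set separates $x_-^>$ from $x^<$. A critical set $C$ separates its neighbours in $\mathcal T$ from each other, but it does not separate adjacent vertices of $\mathcal T\setminus\{C\}$. So $\mathcal T$ has no cycle.

The last two claims follow from the injectivity of $\sigma$ on a sector. For the second, note that $V$ cuts the linear order into finitely many intervals $I$, and the sides of each $sI$ lie in one sector.

(b) Choose a multiple $m$ of the period of the itinerary of $y$ with $\sigma^{2m}y=\sigma^my$. Then $y$ and $\sigma^my$ have the same itinerary and the same image under $\sigma^m$. They are equal by (c.1).

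(c) Distinct sectors are unlinked, so the four sides lie in one sector. By (c.1) their images are again linked. Now iterate.

(d) Suppose $z\ne\theta^+$ is such a side, and let $m$ be a common period. Let $B$ be the inverse branch of $\sigma^m$ along the itinerary. Order the sides linearly starting from $\theta^+$, so that $\theta^0$ comes last. Then $B$ is increasing and fixes $\theta^+$ and $z$. By (c.4) it does not fix $\theta^0$. Hence the sides $u_n^0=B^n(\theta^0)$ strictly decrease and stay after $z$.

By (a), the addresses $u_n$ use only finitely many symbols. So they converge symbol by symbol, from above, to an address $u$ with $\sigma^mu=u$. For large $n$ and all $i<m$, no mark of $\mathbb AV$ lies between $\sigma^iu^+$ and $\sigma^iu_n^0$. Thus $u^+$ has the itinerary of $\theta^+$, and $u=\theta$ by (c.6). But then $u_n^0$ precedes $z$ for large $n$, a contradiction. ∎

In $R$, let $\ell'_x$ be the lift of $\ell_{\sigma x}$ whose bank $\sigma x^<$ lies in the sheet of $x^<$. The *star* of a critical set $C$ is the closure of $\bigcup_{x\in C}\ell'_x$.

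**Lemma 2.** *The surface $R$ is noncompact and simply connected, and its type does not depend on the compatible spider. The tails of the lifts $\ell'_x$ have the cyclic order of their labels.*

*Proof.* Cover $R$ by the open sheets and by one simply connected neighbourhood of each star. For an infinite critical set, include in this neighbourhood the half-plane lying over a small punctured disc about the foot. The nonempty intersections are simply connected, and the nerve is the tree $\mathcal T$. So $R$ is simply connected. It is noncompact because $\pi$ is nonconstant.

An isotopy of the legs relative to their feet does not change $R$. We may therefore compare two spiders with polygonal legs ending in distinct directions. Parametrize the legs piecewise linearly, with unit speed near $\infty$. Corresponding sheets are then related by quasiconformal maps respecting these parametrizations. Only finitely many sets of slits occur, so these maps glue to a quasiconformal homeomorphism. Hence the types agree.

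Finally, take three marks $x_1,x_2,x_3$, and consider the median in $\mathcal T$ of the sectors of the $x_i^<$.

If the median is a critical set $C$, these sides lie in three different arcs of its complement. The gluing arranges the corresponding regions around the star in the order of those arcs.

If the median is a sector $L$, each tail lies either in the sheet of $L$ or beyond one of its slits, and no two lie beyond the same slit. The order of the tails is the order of the corresponding legs and slits in this sheet. The order of the marks is the order of the corresponding places in $L$. These orders agree because $\sigma|_L$ preserves cyclic order. ∎

Assume (c.1)–(c.8) for the rest of this section. Enlarge $\Sigma$ to $\Sigma^*$ by adding $\theta^J$ for every periodic $\theta^F\in\Sigma$. By Lemma 1(c), there is a spider $S=(\ell_x)_{x\in\Sigma^*}$ in which two distinct legs share a foot exactly when their labels are J-marks with the same itinerary. Let $A$ be its set of feet.

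The spider $S$ is compatible. Otherwise two different critical sets would contain J-marks with the same itinerary, contrary to (c.7).

**Lemma 3.** *The lifts $\ell'_x$, $x\in\Sigma^*$, form a spider in $R$ with the same coincidences of feet as $S$. The feet of periodic J-marks in this spider are not branch points.*

*Proof.* The lift $\ell'_x$ starts at the point over $a(\sigma x)$ in the sheet of $x^<$. Suppose this point is the tip of the slit of a critical set $C$. Let $y\in C$ be the element with $y^<$ in the same sector, so that $a(\sigma y)=a(\sigma x)$.

If $x$ is an F-mark, then $\sigma x=\sigma y$, and so $x=y$. If $x$ is a J-mark, it has the itinerary of $y$. It is then not periodic, by (c.5) and Lemma 1(b). Hence $x\in\Sigma$, and $x\in C$ by (c.7). In both cases $C$ is finite by (c.8), and by (c.3) no other label in $\Sigma^*$ starts there.

Every remaining lift starts at an interior point of its sheet. Two such lifts $\ell'_x,\ell'_y$ have the same foot exactly when $x^<,y^<$ lie in one sector and $a(\sigma x)=a(\sigma y)$. For $x\ne y$, this says that they are J-marks with the same itinerary. ∎

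By Lemmas 2 and 3, an orientation-preserving homeomorphism identifies $R$ with $\mathbb C$ so that $\ell'_x=\ell_x$ for all $x\in\Sigma^*$. The projection becomes a map
$$g:\mathbb C\to\mathbb C,\qquad g(\ell_x)=\ell_{\sigma x}.$$
It is a covering of infinite degree over $\mathbb C\setminus A$. Call the feet of periodic J-marks *J-periodic points*.

A *path between punctures* is an open path in $\mathbb C\setminus A$ whose ends tend to points of $A\cup\{\infty\}$. Homotopies are through such paths. A path is *trivial* if it can be homotoped into arbitrarily small neighbourhoods of one puncture. A *loop at $a$* is a path with both ends at $a$.

**Lemma 4.** *Let $\beta$ be a loop at a J-periodic point. For all large $n$, every $g^n$-lift of $\beta$ that is a loop at a J-periodic point is trivial.*

*Proof.* Since $g(S)\subset S$, lifting does not increase the number of crossings with $S$. Only finitely many classes of loops have a bounded number of crossings. If the lemma fails, there are arbitrarily long chains of nontrivial lifts, so some class repeats. We may thus assume that $\beta$ is a nontrivial loop at a J-periodic point $a$, homotopic to one of its $g^m$-lifts $\beta'$.

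Choose $\beta$ with the least number of crossings. This number is positive, since a face has at most one corner at $a$. The loop $\beta'$ has no more crossings than $\beta$, so it is also minimal. Hence it crosses the same legs in the same order, and every crossed leg has a label fixed by $\sigma^m$.

The crossings cut $\beta'$ into pieces. For $0\le i<m$, the $g^i$-image of a piece avoids $g^{-1}(S)$, so it lies in one sheet. Therefore *the two ends of each piece have the same itinerary*. Here an end on a bank is given the itinerary of that side, and an end at $a$ is given the itinerary of the legs at $a$.

The two sides of a periodic J-mark have the same itinerary, by (c.5). If the first leg crossed had a J-label, its foot would therefore be $a$, and the crossing could be removed. So its label is a periodic F-mark $\theta^F$, and some piece has an end on the bank $\theta^+$. By minimality, the other end of that piece is at $a$ or on a different bank. Either case gives a periodic side other than $\theta^+$ with the itinerary of $\theta^+$. This contradicts Lemma 1(d). ∎

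## 4. Realization

Assume (c.1)–(c.9). By (c.9), $g$ is a transcendental entire function precomposed with a homeomorphism. By the measurable Riemann mapping theorem and lifting of isotopies, every orientation-preserving homeomorphism $\varphi$ of $\mathbb C$ has a partner $\psi$ such that $\varphi g\psi^{-1}$ is entire. This defines the pullback map $P[\varphi]=[\psi]$ on the Teichmüller space of $\mathbb C\setminus A$.

The map $P$ strictly decreases distances. Indeed, a Teichmüller map lifts to a map of the same dilatation. The lifted quadratic differential has infinite area, so by Teichmüller's uniqueness theorem the lift is not extremal.

We show that $P$ has a fixed point. We may assume $\#A\ge3$, since otherwise the space is a point. Fix a base point $\tau_0=[\varphi_0]$.

**Proposition 5.** *If $K_j=K(\tau_0,\tau_j)\to\infty$, then for some $n\ge1$,*
$$\liminf_{j\to\infty}K(\tau_0,P^n\tau_j)/K_j<1.$$

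**Existence, given Proposition 5.** Put $b_m=K(\tau_0,P^m\tau_0)$, so that $b_{m+1}\le b_1b_m$. Suppose $(b_m)$ is unbounded. Let $m_j$ be the last time at which $b_m\le j$ before the sequence first exceeds $jb_1^{\,j}$. Then $b_{m_j}>j/b_1$, and $b_{m_j+n}>b_{m_j}$ for $1\le n\le j$. This contradicts Proposition 5.

So the orbit has compact closure. The displacement of $P$ attains its minimum on this closure, and the minimum is zero because $P$ strictly decreases distances.

At the fixed point we obtain a psf entire function $f=\varphi g\psi^{-1}$, with $\psi$ isotopic to $\varphi$ relative to $A$. The legs $\varphi(\ell_x)$, $x\in\Sigma$, satisfy (M1), (M2) and (M4). The J-periodic cycles contain no critical point by Lemma 3, so they are repelling. The feet of F-marks eventually map to critical cycles by (c.4). This gives (M3), so $\Theta$ marks $f$.

### Proof of Proposition 5

**Step 1. Test curves.** For periodic $\theta^F\in\Sigma$, the legs $\ell_{\theta^J}$ and $\ell_{\theta^F}$ are consecutive at $\infty$. Let $e_\theta$ be the arc from $a(\theta^J)$ to $a(\theta^F)$ that follows the first leg almost to $\infty$, crosses the gap, and returns along the second. These two labels are also consecutive in $\mathbb A\Sigma^*$. Hence $e_\theta$ is isotopic to a lift of $e_{\sigma\theta}$.

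Call the arcs $e_\theta$ and the legs with periodic J-labels *periodic arcs*. Each starts at a J-periodic point and is isotopic relative to $A$ to a lift of a periodic arc.

Choose $k$ so that all marks in $\sigma^k\Sigma^*$ are periodic. The foot of each F-mark is the end of a $g^k$-lift of some $e_\theta$. That lift starts at $\infty$ or at a $g^k$-preimage of a J-periodic point. Every such preimage is joined to $\infty$ by a $g^k$-lift of a periodic leg.

We thus obtain a finite family $\mathcal E$ of $g^k$-lifts of periodic arcs, each with distinct endpoints. Their union is connected in the sphere, and their set of endpoints is $A^*\cup\{\infty\}$, where $A\subset A^*\subset g^{-k}(A)$.

For $e\in\mathcal E$, let $\gamma_e$ be the boundary of a thin neighbourhood of $e$. These curves fill $\mathbb C\setminus A^*$. Indeed, a measured lamination crossing none of them would avoid the geodesic representatives of the arcs $e$, whose complementary regions are discs.

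Let $\tau^*$ be the structure defined by $\varphi_0$ on $\mathbb C\setminus A^*$. By compactness of the space of projective measured laminations, there is $M$ with $\mathrm{Ext}_{\tau^*}(\lambda)\le M\max_e i(\lambda,\gamma_e)^2$ for all $\lambda$. The formulas of Kerckhoff and Minsky then give, for every structure $\tau$ on $\mathbb C\setminus A^*$,
$$K(\tau^*,\tau)\le M\max_{e\in\mathcal E}\mathrm{Ext}_\tau(\gamma_e).\tag{1}$$

Choose $\varphi_n$ so that $G_n=\varphi_0g^n\varphi_n^{-1}$ is entire. Let $\chi_j$ be the Teichmüller map with $[\chi_j\varphi_0]=\tau_j$. Let $q_j$ be its unit-area differential, whose horizontal direction is stretched. Pass to a subsequence with $q_j\to q$.

Lift $\chi_j$ through $G_n$ to $\chi_{j,n}$, so that $P^n\tau_j=[\chi_{j,n}\varphi_n]$. Let $E_{j,n}(e)$ be the extremal length of $\gamma_e$ in the structure that $\chi_{j,n}\varphi_n$ defines on $\mathbb C\setminus A^*$.

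Isotope the $\varphi_0$-image of each periodic arc to a simple *staircase*. This is a finite union of horizontal and vertical segments of $q$ that begins and ends vertically, and whose interior avoids zeros and punctures. Let $H>0$ bound the total horizontal length of each staircase. We shall prove that for every $T>0$ and all large $n$,
$$\limsup_{j\to\infty}E_{j,n}(e)/K_j\le 4H/T\qquad(e\in\mathcal E).\tag{2}$$
Forgetting marked points does not increase $K$. So (1) and (2), with $T>4MH$, prove the proposition.

**Step 2. Choice of $n$.** Fix $T$ and $e$, and let $n\ge k$. By lifting isotopies, $\varphi_n(e)$ is isotopic relative to $\varphi_n(A^*)$ to a $G_n$-lift $\eta'$ of one of the staircases $\eta$. Moreover, the image of $\eta'$ after $k$ steps starts at a J-periodic point. The arc $\eta'$ is a staircase for $Q=G_n^*q$. Let $z_0$ be its initial point and $z_1$ its final point; one of them may be $\infty$.

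Let $\hat X$ be the annular cover of $\mathbb C\setminus\varphi_n(A^*)$ associated with a small loop around $z_0$. A punctured neighbourhood of $z_0$ lifts homeomorphically to $\hat X$. Let $\hat\eta$ be the lift of $\eta'$ that starts there. We claim that for large $n$:

(∗) *Every nonsingular vertical segment of length less than $T$ with both ends on the horizontal part of $\eta'$ lifts to a segment with both ends on $\hat\eta$.*

The projections of such segments belong to finitely many parallel families of vertical segments with ends on $\eta$, and these families do not depend on $n$. Joining their ends along $\eta$ to its initial point gives finitely many classes of loops. For large $n$, Lemma 4 shows that the image of our segment after $k$ steps, closed up in the same way, is a trivial loop.

That image and the subarc between its ends therefore form a closed curve which can be homotoped into a small punctured disc about the initial point, with its base point sliding along the arc. Lift this homotopy through the $k$ steps. It avoids $\varphi_n(A^*)$, because $A^*\subset g^{-k}(A)$. It ends in a component of the preimage of the punctured disc. That component is either a small punctured disc about $z_0$ or simply connected. This proves (∗).

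Fix such an $n$, write $E_j=E_{j,n}(e)$, and pass to a subsequence realizing the upper limit in (2).

**Step 3. A limiting function.** Pull back by $\chi_{j,n}$ the unit-area Jenkins–Strebel metric of $\gamma_e$, and divide it by $\sqrt{K_j}$. Call the result $\mu_j$. Every curve in the class of $\varphi_n(\gamma_e)$ has $\mu_j$-length at least $\sqrt{E_j/K_j}$. In natural coordinates of $G_n^*q_j$,
$$\mu_j^2=\rho_j^2\,(dx^2+K_j^{-2}dy^2),\qquad \iint\rho_j^2\,dx\,dy=1.$$
Thus $\omega_j=\rho_j|dx+i\,dy|$ is a conformal metric of area one on $\mathbb C$, and $\mu_j\le\omega_j$.

Let $\Omega$ be the plane minus the $G_n$-preimages of the punctures and of the zeros of $q$. Its preimage $\hat\Omega\subset\hat X$ is connected. From now on $x,y$ are natural coordinates of $Q$. Since $q_j\to q$ and $K_j\to\infty$,
$$\mu_j(\partial_y)/\omega_j(\partial_y)\to0\quad\text{locally uniformly on }\Omega.\tag{3}$$

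For $z\in\hat X$, let $U_j(z)$ be the infimum of the $\mu_j$-lengths of loops based at $z$ that generate $\pi_1(\hat X)$. Moving $z$ along a path changes $U_j$ by at most twice the $\mu_j$-length of that path. Hence
$$|dU_j|\le2\omega_j,\qquad \partial_yU_j\to0\ \text{ in }L^2_{\rm loc}(\hat\Omega).\tag{4}$$

By Cauchy–Schwarz, a round annulus whose radii have ratio $e^N$ contains a concentric circle of $\omega_j$-length at most $\sqrt{2\pi/N}$. Given $\varepsilon>0$, we can therefore fix annuli around $z_0$ and $z_1$, arbitrarily close to these points, that contain circles of $\omega_j$-length at most $\varepsilon$ for every $j$.

The first and last vertical segments of $\eta'$ cross these annuli. Take thin $Q$-rectangles $B_0,B_1$ around compact parts of the corresponding segments of $\hat\eta$, such that every vertical segment of $B_i$ projects across the annulus at $z_i$.

Each vertical segment of $B_0$ contains a point where $U_j\le\varepsilon$. By (4), the mean of $U_j$ on $B_0$ is at most $\varepsilon+o(1)$. The Poincaré inequality now shows that $U_j$ is bounded in $W^{1,2}_{\rm loc}(\hat\Omega)$. Pass to a subsequence such that $U_j\to U$ weakly in this space and strongly in $L^2_{\rm loc}$, and $\omega_j\to\omega$ weakly in $L^2(\mathbb C)$. Then
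$$U\ge0,\qquad\partial_yU=0,\qquad |dU|\le2\omega,\qquad \mathrm{area}(\omega)\le1.$$
So $U$ is locally an absolutely continuous function of $x$ alone. Letting $B_0$ become thin and then $\varepsilon\to0$, we find that $U=0$ on the first segment of $\hat\eta$.

Let $u$ be the value of $U$ on the last segment. If $B_1$ is thin, (4) gives a point of $B_1$, lying over the short circle around $z_1$, at which $U_j\le u+\varepsilon+o(1)$. Project a nearly minimizing loop at this point and follow it by the short circle, suitably oriented. The resulting curve is in the class of $\varphi_n(\gamma_e)$. Hence
$$\lim_j\sqrt{E_j/K_j}\le u.\tag{5}$$

**Step 4. The bound on $u$.** Let $Z$ be the set of points $z$ on the horizontal part of $\hat\eta$ such that $U(z)>0$ and $U(z')>U(z)$ for all later points $z'\in\hat\eta$. Then $U$ is injective on $Z$. For $0<c<u$, the last point of $\hat\eta$ with $U\le c$ belongs to $Z$. By absolute continuity,
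$$u\le\int_Z|\partial_xU|\,dx.\tag{6}$$

Discard from $Z$ the corners and the finitely many points whose vertical trajectory leaves $\hat\Omega$ within length $T$. For $z\in Z$, let $I_z$ be the projection to $\mathbb C$ of the open vertical segment of length $T$ centered at $z$.

*The segments $I_z$ are embedded and pairwise disjoint.* Otherwise a vertical segment of length in $(0,T)$ joins the projections of two points $z,z'\in Z$. By (∗) it lifts to a segment from $z$ to $z'$. Thus $U(z)=U(z')$, so $z=z'$. It follows that $z$ lies in an open cylinder of closed vertical leaves in $\hat X$. There are two cases.

- Suppose these leaves are essential. Then they generate $\pi_1(\hat X)$. By (3) their mean $\mu_j$-length tends to zero, so $U(z)=0$. This contradicts $z\in Z$.
- Suppose they bound discs. Take a nearby leaf $c$ enclosing $z$. Every essential loop based inside $c$ meets $c$, so $U_j\ge\min_cU_j$ inside $c$. Average this inequality over nearby points and nearby leaves, and use (4). In the limit, $U(z)\ge U|_c$. But the proper arc $\hat\eta$ meets $c$ after $z$. This also contradicts $z\in Z$.

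The function $|\partial_xU|$ is constant along vertical segments. By (6) and Cauchy–Schwarz,
$$1\ \ge\ \mathrm{area}_\omega\Big(\bigcup_{z\in Z}I_z\Big)\ \ge\ \frac T4\int_Z|\partial_xU|^2dx\ \ge\ \frac{Tu^2}{4H}.$$
Together with (5), this proves (2) and Proposition 5. ∎

## 5. Spiders of entire functions, necessity and uniqueness

Let $f$ be a transcendental psf function, and let $A$ be a finite forward invariant set containing its singular values. A transcendental entire function with only one singular value omits that value, so $\#A\ge2$. Give $X=\mathbb C\setminus A$ its hyperbolic metric. Lifting by $f$ strictly shortens curves, since $f^{-1}(X)\subsetneq X$.

Call a path between punctures *periodic* if it is homotopic to one of its own $f^m$-lifts, for some $m\ge1$.

**Lemma 6.**

*(a) A periodic path between repelling periodic points is trivial.*

*(b) Let $a\in A$ be a repelling fixed point of $f^m$. The successive $f^m$-lifts, starting at $a$, of a leg at $a$ lie in finitely many homotopy classes. In particular, one of them is periodic.*

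*(c) Consider periodic paths from repelling periodic points to $\infty$ or to superattracting periodic points. Their geodesic representatives are simple, and any two are equal or disjoint.*

*Proof.* (a) Choose small linearizing discs at the endpoints. A nontrivial path determines two distinct lifts of the punctured discs to the universal cover. A geodesic segment realizes the positive distance between them. The appropriate $f^m$-lift of this segment is shorter and joins the same two sets, a contradiction.

(b) Let $X_0$ be $X$ minus small horodisc neighbourhoods of the punctures. Choose them so that simple geodesic legs meet them only in their end segments.

On $f^{-m}(X_0)$, lifting contracts the metric by a uniform factor $\kappa<1$. On bounded parts this follows from compactness. Near $\infty$, Koebe's theorem bounds the derivative of an inverse branch with value $z$ by $O(|z|)$, whereas the hyperbolic density is $O(1/(|z|\log|z|))$.

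Let $N$ be the length in $X_0$ of a geodesic leg at $a$. The lift of its first segment stays in the horodisc at $a$. The lift of its middle part has length at most $\kappa N$. The function $f^m$ is bounded outside the horodisc at $\infty$. So the lifted last segment, up to its final entry into that horodisc, is the lift of a segment of bounded length.

Hence the next class has $N'\le\kappa N+\mathrm{const}$. These lengths stay bounded, and only finitely many classes have bounded length.

(c) Let $\gamma_1,\gamma_2$ be two such geodesics, possibly equal, with common period $m$. Each crossing defines a path that follows $\gamma_1$ from its start to the crossing and returns along $\gamma_2$. This path is nontrivial, because crossing geodesics in the universal cover have no common endpoint. Let $\mathcal B$ be the finite set of these classes.

The $f^m$-lifts homotopic to $\gamma_1,\gamma_2$ must meet in the universal cover whenever the geodesics cross there. Projecting these meetings by $f^m$ shows that each class in $\mathcal B$ is a lift of a class in $\mathcal B$. If $\mathcal B$ were nonempty, it would contain a periodic class, contrary to (a). ∎

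An *extended marking* is a spider satisfying (M1)–(M4), with $\Sigma$ replaced by a finite invariant label set $\Lambda\supset\Sigma$. Each side lies in a *gap* between consecutive labels, and so determines an end of a face of $S$. In the same way it lies in a gap of $\mathbb A\Lambda$, and determines an end of a face of $f^{-1}(S)$.

**Lemma 7.** *For an extended marking, (c.2) and (c.8) hold. If the feet of $V$ are distinct, then (c.1) holds. Whenever (c.1) holds, $S$ is compatible and $f:\mathbb C\to\mathbb C$ is isomorphic to $\pi:R\to\mathbb C$, respecting labels. In particular, (c.9) holds.*

*Proof.* Condition (c.8) follows from (M2).

The stars form a locally finite family of disjoint closed sets. The lines of an infinite star can be connected inside an asymptotic tract that meets no other star. The complement of a star has one component for each pair of consecutive lifts in it, and each other star lies in one such component.

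This gives (c.2) and the order type of the critical sets. It also shows that the components of the complement of all the stars correspond to the sectors, and that $\mathcal T$ is connected. Call these components *pieces*.

Suppose the feet of $V$ are distinct. Then $\mathbb C\setminus\bigcup_{v\in V}\ell_v$ is simply connected and contains no singular value. A piece consists of one lift of this domain together with unramified lifts of slits. So $f$ maps the piece bijectively onto a slit plane, and (c.1) follows.

In general, (c.1) says that a piece contains exactly one lift of each gap, and hence of each face of $S$. So $f$ maps it bijectively onto the plane slit along the legs of the adjacent critical sets. No two of these slits share a foot, since the piece is connected. The pieces are glued exactly as in $R$. ∎

Lemma 7 and §4 prove part 1 of the Theorem.

**Lemma 8.** *Consider an extended marking satisfying (c.1), in which legs with a common foot have the same itinerary.*

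*(a) Let $Y$ be a finite invariant set of periodic sides containing both sides of every periodic J-label. Let $y\ne z$ be consecutive, counterclockwise, among the elements of $Y$ with a given itinerary. Suppose $(y,z)$ is not of the form $(x^<,x^>)$ for a J-mark $x$. Then the gaps of $y$ and $z$ belong to one face of $S$, and the chord joining them in that face is periodic.*

*(b) J-labels with the same itinerary have the same foot.*

*Proof.* A periodic J-label has a noncritical foot, so its two sides have the same itinerary.

(a) Suppose the faces differ. Then two legs with a common foot have labels $x\in(y,z)$ and $x'\in(z,y)$. By Lemma 1(c), they have the itinerary of $y$. By Lemma 1(b), $x$ is periodic. Both sides of $x$ then lie in $Y$ and have this itinerary. This forces $(y,z)=(x^<,x^>)$, which was excluded.

The shift permutes $Y$ and preserves the cyclic order of sides with a common itinerary. So the hypotheses also hold for $(\sigma y,\sigma z)$.

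Lift the chord of $(\sigma y,\sigma z)$, starting in the gap of $y$. The lift stays in one sheet, so it ends in the gap of $z$. It also avoids $S'$. By (M2) it is isotopic to the chord of $(y,z)$. Iterating proves periodicity.

(b) Take $Y$ to consist of the sides of the periodic J-labels. Let $x,x'$ be consecutive periodic J-labels with the same itinerary. The chord from $x^>$ to $x'^<$, together with the two legs, gives a periodic path between their feet. These feet coincide by Lemma 6(a).

The preperiodic case follows by lifting, since $\ell'_x$ starts at the point over $a(\sigma x)$ in the sheet of $x^<$. ∎

**Proof of part 2 of the Theorem.** Let $\Theta$ satisfy (c.1)–(c.7) and mark $f$. We first show that J-labels $x,y$ with a common foot have the same itinerary.

If the foot is periodic, its orbit is noncritical. Each point of the orbit then lies inside one sheet, together with all lifts starting there, and the claim follows.

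Otherwise use induction on the preperiod of the foot. The noncritical case is immediate. Suppose the foot is the critical point of $C$. By induction, $\sigma x$ has the itinerary of $\sigma C$, so $x$ has the itinerary of an element of $C$. By (c.7), $x\in C$, and likewise $y\in C$. Hence $x=y$ by (c.3).

Together with Lemma 8(b) and (M3), this shows that $\Theta$ determines which legs share a foot.

Now let $\Theta$ mark $f_1$ and $f_2$, with spiders $S_1,S_2$ and sets of feet $A_1,A_2$. There is an orientation-preserving homeomorphism $\varphi$ taking $S_1$ to $S_2$, leg by leg. By Lemma 7 it lifts, sheet by sheet, to a homeomorphism $\psi$ that respects labels and satisfies $f_2\psi=\varphi f_1$.

By (M2), the spiders $\psi(S_1)$ and $\varphi(S_1)$ are isotopic. Since the faces are discs, $\psi$ is isotopic to $\varphi$ relative to $A_1$. So $[\mathrm{id}]$ and $[\varphi]$ are both fixed by the pullback map of $f_1$. They coincide because that map strictly decreases distances.

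Thus $\varphi$ is isotopic to an affine map $\alpha$. Lifting the isotopy gives an affine map $\alpha'$ with $f_2\alpha'=\alpha f_1$ and $\alpha'=\alpha$ on $A_1$. Since $\#A_1\ge2$, we have $\alpha'=\alpha$. ∎

## 6. Every function has a portrait

We prove part 3 of the Theorem. Let $f$ be a transcendental psf function.

**Periodic legs.** For each superattracting cycle, choose an internal ray fixed by the first return map, and take its images. This gives one ray $e_c$ at each superattracting periodic point $c$. Let $A$ consist of the postsingular set and the landing points of these rays. Interior points of the rays are not preperiodic, so they avoid $A$.

Take all classes of periodic paths from repelling periodic points of $A$ to $\infty$, and call them *J-legs*. By Lemma 6, every such point has at least one. By the same lemma, the geodesic representatives of the J-legs and of the $e_c$ are simple and pairwise disjoint. In particular there are only finitely many. Lifting along the cycles permutes them and preserves their cyclic order at each repelling periodic point.

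If two rays $e_c,e_{c'}$ land at the same point, then each of the two angles between them contains a J-leg. Indeed, the arc $e_c\cup e_{c'}$ does not separate the plane, so some leg leaves through the given angle and avoids this arc. Its lifts under an iterate fixing both rays have the same properties, and Lemma 6(b) applies.

So each $e_c$ is immediately preceded, counterclockwise at its landing point, by a J-leg. Call this leg its *companion*. Different rays have different companions. The *F-leg* of $c$ follows $e_c$ almost to the landing point and then runs to $\infty$ alongside the companion. It immediately follows its companion at $\infty$.

The J-legs and F-legs form a spider $S_0$ of pairwise nonhomotopic legs, which lifting permutes up to homotopy. Hence there is a homeomorphism $h$, isotopic to the identity relative to $A$, such that $g=f\circ h$ permutes the legs of $S_0$.

**The other legs.** Distinguish one leg at each periodic point of $A$. Treat the nonperiodic points $a\in A$ in order of increasing preperiod. Give $a$ a single, distinguished leg, namely a $g$-lift of the distinguished leg at $f(a)$. This is Poirier's hierarchic selection.

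We obtain a spider $S$ with $g(S)\subset S$, and $S'=h(S)$ consists of $f$-lifts of legs of $S$.

**Labels.** In each tract over $\infty$, the tails of the lifts form a sequence indexed by $\mathbb Z$. This sequence runs periodically through the legs of $S$ in their cyclic order.

Cut the cyclic order of all tails just before the tails of one tract. This orders the lifts linearly. It therefore orders the legs of $S'$, and hence those of $S$. Split each sequence of tails into blocks, each beginning with a lift of the least leg. The blocks form an alphabet $\mathbb A$.

The $n$-th symbol of the *address* of a leg $\ell$ is the block containing $h(g^n\ell)$. The address is a nondecreasing function of the leg. Attach the superscript $J$ or $F$ according to whether the foot lies in the Julia or the Fatou set. We check that these labels are distinct and correctly ordered.

Suppose two periodic J-legs $\ell<\tilde\ell$ have the same address. Consider the path that goes out along $\ell$, turns counterclockwise near $\infty$, and returns along $\tilde\ell$. At every step the two legs lift into one block, so this path is periodic. By Lemma 6(a), $\ell$ and $\tilde\ell$ are homotopic, a contradiction.

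The lifts in $S'$ of a periodic F-leg and its companion are consecutive in one tract. So the F-leg is not the least leg, and no block boundary falls between such lifts. Hence the two legs have the same address, with the J-leg first.

Two distinct preperiodic legs with the same address keep their order under iteration, which reduces them to the periodic case. Thus (M1)–(M3) hold.

For each singularity, take the labels of all lifts starting there of the distinguished leg at its value. These sets form a portrait $\Theta$, and $S$ is an extended marking. Its restriction to $\Sigma$ is a marking.

**The conditions.** Lemma 7 gives (c.1), (c.2), (c.8) and (c.9). A critical point in $A$ carries only one leg, which gives (c.3). Every superattracting cycle contains a critical point, and no repelling cycle does. This gives (c.4) and (c.5).

Only repelling periodic points carry several legs, and their orbits are noncritical. So Lemma 8 applies to $S$.

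*Condition (c.7).* Suppose $x$ is as in (c.7) and has the itinerary of $y\in C$. By Lemma 8(b), $a(\sigma x)=a(\sigma y)$. Since $x^<$ and $y^<$ lie in one sector, $\ell'_x$ starts at the singularity of $C$.

If $x$ lies in a critical set, that set must be $C$. If $x\in\Sigma$, its foot is a nonperiodic critical point. Then $\ell'_x$ was chosen as a lift of the distinguished leg, so again $x\in C$.

*Condition (c.6).* Suppose $t\ne\theta$ violates (c.6). Let $Y$ consist of the sides of the periodic J-labels and the orbits of $\theta^+$ and $t^+$. Let $z$ be the next element of $Y$ after $y=\theta^+$ with the same itinerary.

Form a path that follows the companion $\ell_{\theta^J}$ almost to $\infty$, crosses $\ell_{\theta^F}$, and follows the chord of Lemma 8(a) to the gap of $z$. This path is periodic, so it is homotopic to a J-leg of $S$. Its single crossing with $\ell_{\theta^F}$ is therefore removable. In the universal cover it must then share its endpoint over $\infty$ with the crossed leg. So the chord is trivial. A chord between different gaps has feet on both sides, so $y$ and $z$ lie in the same gap.

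The same argument applies to $y_n=\sigma^ny$ and $z_n=\sigma^nz$. The gap beginning at $y_{n+1}$ lifts to the gap of $\mathbb A\Lambda$ beginning at $y_n$. This lifted gap lies in one sector, so it contains $z_n$ by (c.1). It is an interval of the linear order, so $y_n<z_n$ for all $n$.

Now prefix the interval $[y_{n+1},z_{n+1}]$ by the first symbol of $y_n$. The result lies in one sector, so its right end is $z_n$. Hence $y_n$ and $z_n$ have the same first symbol for every $n$. Then $z$ has address $\theta$ and $z>\theta^+$, which is impossible.

This completes the proof of the Theorem. ∎

## 7. The labels are external addresses

We recall the standard coding [BR]. Take a large disc $D\supset A$ and a curve $\delta$ from $\partial D$ to $\infty$ that avoids the closures of the tracts. Put $W=\mathbb C\setminus(\overline D\cup\delta)$. The components of $f^{-1}(W)$ are the *fundamental domains*.

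Fix $\zeta\in W$ and an eventually periodic sequence $\theta$ of fundamental domains. There is one component of $f^{-n}(W)$ whose $i$-th image tends to $\infty$ through $\theta_i$ for each $i<n$. Let $\zeta_n(\theta)$ be the preimage of $\zeta$ in it. The filament (generalized dynamic ray) of address $\theta$ *lands* at $a$ if $\zeta_n(\theta)\to a$; see [BR, §6].

**Proposition 9.** *Suppose $\Theta$ marks $f$. Then one can choose $\delta$ and label the fundamental domains in order by $\mathbb A$ so that, for every $\theta^J\in\Sigma$, the filament of address $\theta$ lands at $a(\theta^J)$.*

*Proof.* Take a bouquet of circles in $D\setminus A$ that carries the fundamental group, with its vertex on a leg. Its preimage $\Gamma$ is a connected, locally finite graph. Choose vertices of $\Gamma$ on lifts with increasing, cofinal labels. A subsequence converges to an end of $\Gamma$, which is represented by a simple ray.

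Any two tails, joined by a compact arc, form a line that meets $\Gamma$ in a compact set. So the ray eventually lies on the same side of this line as the chosen vertices. The ray therefore tends to $\infty$ at the cut of the linear order of the labels. Extend it within the connected set $f^{-1}(D)$ to a point of $A$, and let $\delta$ be its part after its last visit to $\overline D$.

Put $S_0=S$ and $S_1=S'$. Lifting the isotopy from $S_{n-1}$ to $S_n$ gives an isotopy from $S_n$ to a spider $S_{n+1}$. The tails of $S_1$ lie in $W$, in the linear order of their labels. Hence each fundamental domain contains the tails of exactly those lifts of $S_1$ that have one particular first symbol. Label the domain by that symbol.

From $S_1$ on, the isotopies keep the tails in the tracts, and so away from $\delta$. From $S_2$ on, they therefore keep each tail in its fundamental domain.

Let $x=\theta^J\in\Sigma$. Let $\beta_x$ be a path that goes from $\zeta$ within $W$ to the tail of $\ell'_x$, and then along this leg to its foot. Applying the previous paragraph to the leg of $S_{n+1}$ labelled $x$, we see that an $f^n$-lift of $\beta_{\sigma^nx}$ joins $\zeta_n(\theta)$ to $a(x)$.

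Suppose $x$ is periodic. Each of the finitely many paths $\beta_{\sigma^nx}$ consists of a part in a linearizing disc and a part of finite hyperbolic length. The lifts of the first part shrink to the puncture $a(x)$. The lifts of the second part have bounded hyperbolic length, so they converge to this puncture too. The preperiodic case follows by finitely many further lifts. ∎

## References

[BFH] B. Bielefeld, Y. Fisher, J. Hubbard, *The classification of critically preperiodic polynomials as dynamical systems*, J. Amer. Math. Soc. 5 (1992).

[BR] A. M. Benini, L. Rempe, *A landing theorem for entire functions with bounded post-singular sets*, Geom. Funct. Anal. 30 (2020); arXiv:1711.10780.

[Do] P. Doyle, *Random walk on the Speiser graph of a Riemann surface*, Bull. Amer. Math. Soc. 11 (1984).

[HS] J. Hubbard, D. Schleicher, *The spider algorithm*, Proc. Sympos. Appl. Math. 49 (1994).

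[HSS] J. Hubbard, D. Schleicher, M. Shishikura, *Exponential Thurston maps and limits of quadratic differentials*, J. Amer. Math. Soc. 22 (2009).

[Ke] S. Kerckhoff, *The asymptotic geometry of Teichmüller space*, Topology 19 (1980).

[LSV] B. Laubner, D. Schleicher, V. Vicol, *A combinatorial classification of postsingularly finite complex exponential maps*, Discrete Contin. Dyn. Syst. 22 (2008).

[MB] H. Mihaljević-Brandt, *A landing theorem for dynamic rays of geometrically finite entire functions*, J. London Math. Soc. 81 (2010).

[Me] S. Merenkov, *Determining biholomorphic type of a manifold using combinatorial and algebraic structures*, thesis; arXiv:1305.5230.

[Mi] Y. Minsky, *Teichmüller geodesics and ends of hyperbolic 3-manifolds*, Topology 32 (1993).

[MPR] M. Mukundan, N. Prochorov, B. Reinke, *Dynamical approximations of postsingularly finite entire maps*, arXiv:2305.17793.

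[Po] A. Poirier, *On postcritically finite polynomials, part one: critical portraits*, arXiv:math/9305207; see also Fund. Math. 203 (2009).

[PPRS] D. Pfrang, S. Petrat, B. Reinke, D. Schleicher, *Filament pairs, dynamic partitions, and spiders for post-singularly finite entire functions*, arXiv:2109.06863.

[PRS] D. Pfrang, M. Rothgang, D. Schleicher, *Homotopy Hubbard trees for post-singularly finite exponential maps*, arXiv:1812.11831.

[Re] L. Rempe, *Siegel disks and periodic rays of entire functions*, J. Reine Angew. Math. 624 (2008).

[Sh] S. Shemyakov, *A topological characterization of certain postsingularly finite entire functions: transcendental dynamics and Thurston theory*, thesis, Aix-Marseille Université.

[vS] S. van Strien, *The Thurston algorithm for general entire maps on the complex plane: Existence and uniqueness*, arXiv:2611.27925.
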